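\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)}}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
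\newcommand{\bx}{\mathbf x}
\newcommand{\SPT}{\mathrm{SPT}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\ev}{\operatorname{ev}}

\title[Crystalline phases in two dimensions]{Classification of crystalline symmetry protected phases in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a wallpaper group extended by a finite group of internal symmetries, with antiunitary elements allowed.
We show that the stable phases of $G$-invariant short-range entangled states of two-dimensional quantum spin systems are classified by a twisted third cohomology group of $G$, as predicted by the crystalline equivalence principle.
The unit cell is never enlarged, and no assumption is made on the correlation length relative to it.
We also show that every phase has representatives of arbitrarily small correlation length.
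The proof adapts the averaging method behind the classification of anomalous actions with the Rokhlin property, with Rokhlin towers supplied by ancillas in a product state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A state of a quantum spin system is short-range entangled if a finite-time evolution by an almost local interaction turns it into a product state.
Such evolutions are the ones produced by paths of gapped Hamiltonians \cite{BMNS}.
When both states and interactions are required to respect a symmetry, the short-range entangled states split into \emph{symmetry protected topological} (SPT) phases.
For a finite group $K$ acting on-site in dimension $d\leq2$, Chen, Gu, Liu and Wen predicted that these phases form the group $H^{d+1}(K,U(1))$ \cite{CGLW}.
For $d=1$ this is proved in \cite{KSY}.
For $d=2$, Ogata and Sopenko constructed an index \cite{Og,So}, and Bols, De Roeck, De Wilde and Carvalho classified the states that admit a symmetric entangler \cite{BDDC}.

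The symmetries of a crystal also move the sites.
The \emph{crystalline equivalence principle} of Thorngren and Else \cite{TE} (see also \cite{JR}) predicts that the classification is the same as if the whole symmetry group acted on-site, with orientation-reversing elements treated as antiunitary.
The principle is widely used, but its derivations apply to special states.
These are slowly varying states in \cite{TE}, tensor networks in \cite{JR}, and states whose correlation length is much smaller than the unit cell in \cite{HSHH,ET}.
That such states represent all phases is a hypothesis; see \cite{SA} for a recent discussion of the status of the principle.

The rigorous results known to us bound the set of phases from below.
Jappens constructed the additional indices that arise from translation invariance in two dimensions \cite{Ja}.
Kubota showed that an assembly map into his version of the group of crystalline invertible phases is split injective \cite{Ku}.
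Neither result shows that states with equal invariants lie in the same phase.
In this paper we prove the principle for short-range entangled states in two dimensions.
Precise definitions are given in Section \ref{sec:prelim}.

\begin{introthm}\label{thm:A}
Let $G$ be a discrete group acting properly and cocompactly by isometries on $\bR^2$, and let $\tau:G\to\{\pm1\}$ be a homomorphism specifying the antiunitary elements.
Then the stable phases of $G$-invariant short-range entangled states form a group under stacking, and there is an isomorphism
\[
\ind:\SPT(G,\tau)\longrightarrow H^3(G,\bT^\epsilon),
\]
where $g$ acts on $\bT=\bR/\bZ$ by the sign $\epsilon(g)=\tau(g)\det(g)$.
\end{introthm}

The action may have a finite kernel, and the resulting extension of a wallpaper group need not split.
The completeness of the invariant appears to be new already for translations alone.

\begin{introcor}\label{cor:B}
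For a finite unitary on-site symmetry $K$, the translation invariant SPT phases on $\bZ^2$ form the group
\[
H^3(K,\bT)\oplus H^2(K,\bT)^2\oplus H^1(K,\bT).
\]
In particular, after adding ancillas, every translation invariant short-range entangled state on $\bZ^2$ is prepared from a product state by an interaction that is invariant under all translations.
\end{introcor}

We also obtain the hypothesis on correlation lengths mentioned above.

\begin{introthm}\label{thm:C}
For every $\delta>0$, each phase in $\SPT(G,\tau)$ contains a state that is prepared from a product state by commuting gates of diameter less than $\delta$.
\end{introthm}

Our method comes from the classification of anomalous actions of finite groups with the Rokhlin property by Gir\'on Pacheco and Szab\'o \cite{GS}, which builds on work of Izumi \cite{Iz}.
In \cite[Section 3]{GS}, a solution of the non-equivariant problem is moved around by the group, and the copies are patched together along a Rokhlin partition of unity.
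The only obstruction is a scalar $3$-cocycle, and an iteration turns the approximate solution into an exact one.
We follow this scheme with an interaction that disentangles the state in place of a $*$-homomorphism.

Two new difficulties arise.
First, the patching must be local, so different regions of the plane use different translates of the interaction, and the seams between them have to be repaired.
Second, $G$ is infinite.
Any fixed division of the plane into large regions breaks the translation symmetry, and no finite-dimensional ancilla carries a Rokhlin partition for $G$.
We therefore let the regions be random.
Ancillas in a uniform superposition provide independent random labels, and a local rule turns these into a sparse net of group elements.
The events ``$g$ is the point of the net closest to $z$'' take the place of the Rokhlin projections, as in the Rokhlin lemma of ergodic theory \cite{OW}.
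The rule fails with a very small probability, and the final iteration removes the resulting error.

Several other ingredients have precursors.
The seams are the decorated domain walls of \cite{CLV}, and their treatment is related to the hole punching of \cite{KR} and to the use of Uhlmann's theorem for spin chains in \cite{KSY,DFC}.
The iteration uses local indistinguishability in the spirit of \cite{BHM}.
The index is defined by descent, as in \cite{EN}, in a coarse chain complex, as in \cite{KS}.
Our model states are the crystalline versions of those in \cite{CGLW}.

The paper is organised as follows.
Section \ref{sec:prelim} fixes the setting.
In Section \ref{sec:close} we show that a state locally close to a product state is in the trivial phase, and in Section \ref{sec:glue} we repair seams.
Section \ref{sec:exist} contains the Rokhlin lemma and the existence and uniqueness theorem for covariant families of disentanglers.
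Section \ref{sec:coh} treats the cohomological obstruction.
In Section \ref{sec:class} we define the index and determine its kernel, and in Section \ref{sec:range} we determine its range and finish the proofs.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}
Throughout, $G$, $\tau$ and $\epsilon$ are as in Theorem \ref{thm:A}, and $\bT$ is written additively.
The group $G$ contains $\bZ^2$ with finite index.
Hence it is amenable, and by transfer $H^3(G,\bT^\epsilon)$ has finite exponent \cite[Chapter III]{Br}.

A \emph{lattice} is a $G$-set with finitely many orbits together with an equivariant map to $\bR^2$.
Distances between its points are measured in $\bR^2$.
A closed ball $B(x,r)$ contains $O(1+r^2)$ of its points.
We regard $G$ as a lattice via $g\mapsto g\cdot0$.
We write $X^{+r}$ for the $r$-neighbourhood of $X$.
A function is \emph{rapidly decreasing} if it is $O(r^{-p})$ for every $p$.
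\end{notation}

\subsection{Spin systems and phases}

A \emph{spin system} consists of a lattice $\Lambda\subset\bR^2$ of sites, finite-dimensional Hilbert spaces $\cH_x$ for $x\in\Lambda$, and maps $U_g:\cH_x\to\cH_{gx}$ with $U_gU_h=U_{gh}$.
The map $U_g$ is unitary if $\tau(g)=1$ and antiunitary otherwise.
We let $A=\bigotimes_x\mathcal B(\cH_x)$, write $A_X$ for the subalgebra of the sites in $X$, and write $|X|$ for their number.
The maps $U_g$ induce linear or antilinear automorphisms $\beta_g$ of $A$.
A state $\psi$ is \emph{invariant} if $\psi(\beta_g(a))=\psi(a)$ for all $g$ and all self-adjoint $a$.
Systems and states are \emph{stacked} by taking sitewise tensor products.

A \emph{trivial product state} is the product state $\psi_\Omega$ of unit vectors satisfying $U_g\Omega_x=\Omega_{gx}$.
We put $e_x=1-|\Omega_x\rangle\langle\Omega_x|$.
Comparing fidelity and trace distance on finite sets gives, for every state $\sigma$ and every $X$,
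\begin{equation}\label{eq:fid}
\|(\sigma-\psi_\Omega)|_{A_X}\|\leq2\Big(\sum_{x\in X}\sigma(e_x)\Big)^{1/2}.
\end{equation}

\begin{definition}
An \emph{interaction} $\Phi$ is a family of skew-adjoint elements $\Phi_{z,r}(t)\in A_{B(z,r)}$, for $z\in G$ and $r\in\bN$, that are piecewise continuous in $t\geq0$ and vanish after some time $T$, such that $\sup_{z,t}\|\Phi_{z,r}(t)\|$ is rapidly decreasing in $r$.
It is \emph{symmetric} if $\beta_g(\Phi_{z,r}(t))=\Phi_{gz,r}(t)$.
\end{definition}

Terms indexed by another lattice can be shared equally among the nearest points of $G$, which we do without comment.
We write $\Phi_z$ for the collection of terms with first index $z$.
Two interactions \emph{agree on $Y$} if they have the same $\Phi_z$ for all $z$ located in $Y$.
For bounded $B\subset\bR^2$, let $U_B$ be the final value of the solution of $\dot U=\sum_{z\in B}\sum_r\Phi_{z,r}U$ with $U(0)=1$.
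The limit $\alpha_\Phi(a)=\lim_BU_B^*aU_B$ exists and defines an automorphism \cite{NSY}.
We put $\psi^\Phi=\psi\circ\alpha_\Phi$.
Interactions can be concatenated and reversed in time.

\begin{definition}
An \emph{SPT state} is an invariant state of the form $\phi^\Phi$, where $\phi$ is a pure product state and $\Phi$ is an interaction, neither of which needs to be symmetric.
\emph{Stable equivalence} of SPT states is the equivalence relation generated by evolution with symmetric interactions, stacking with trivial product states, and sitewise unitaries intertwining the maps $U_g$.
The classes form a commutative monoid $\SPT(G,\tau)$ under stacking.
\end{definition}

These are the conventions of \cite{So}, extended to spatial and antiunitary symmetries.
Stacking with the spaces $\bC\oplus\overline{\cH_x}$, in the vectors $1\oplus0$, produces a system that admits a trivial product state.
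We therefore always assume that a reference state $\psi_\Omega$ is given.
Every SPT state is then of the form $\psi_\Omega^\Phi$.

Any two trivial product states on one system are related by a symmetric interaction.
Indeed, at a representative $x$ of an orbit, $\langle\Omega_x,\Omega'_x\rangle$ is real if $x$ is fixed by an antiunitary element, and otherwise it can be made real by a change of phase.
One then uses a real multiple of $|\Omega'_x\rangle\langle\Omega_x|-|\Omega_x\rangle\langle\Omega'_x|$.

\subsection{Asymptotic conventions and locality}

Our constructions depend on an integer $n\geq2$, which is suppressed from the notation.
Assertions are meant for all sufficiently large $n$.
The spaces $\cH_x$ may depend on $n$, but the set of sites does not, and no estimate depends on $\dim\cH_x$.

A quantity is \emph{polynomial} if it is at most $n^k$ for some $k$, and \emph{negligible} if it is $O(n^{-p})$ for every $p$.
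These bounds are always uniform in positions, configurations and similar parameters.
We write $a\approx b$ if the distance between $a$ and $b$ is negligible.
A statement about \emph{polynomial balls} is meant for balls of radius $n^l$, for each fixed $l$.

An interaction is \emph{bounded} if its duration and its decay are bounded independently of $n$.
It is \emph{polynomial} if its duration, the norms of its terms and the radii of its non-zero terms are polynomial.
A concatenation of a fixed number of interactions of these two kinds is \emph{tame}.

We use the Lieb--Robinson bound \cite[Section 3]{NSY} in the following form.
If $\alpha$ is the evolution between any two times, and $a\in A_X$ and $b\in A_Y$ are contractions with $X$ finite and $d(X,Y)>0$, then
\[
\|[\alpha^{\pm1}(a),b]\|\leq|X|\,h(d(X,Y)).
\]
For a bounded interaction, $h$ is rapidly decreasing and independent of $n$.
If the terms $\Phi_Z$ have supports $Z$ of diameter at most $\rho$, one can take
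\begin{equation}\label{eq:LR}
h(d)=2e^{6J-d/\rho},\qquad J=\int\sup_y\sum_{Z\ni y}|Z|\,\|\Phi_Z(t)\|\,dt.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\Phi$ and $\Phi'$ be tame.
There are a polynomial $R_0\geq n$ and a non-increasing, rapidly decreasing function $f$ independent of $n$, both depending only on the bounds for $\Phi$ and $\Phi'$, such that the following holds for contractions $a\in A_X$.
\begin{enumerate}
\item\label{L1} If $X$ is finite and $r\geq R_0$, then $\alpha_\Phi^{\pm1}(a)$ is within $|X|f(r)$ of a contraction in $A_{X^{+r}}$, which is positive if $a$ is.
\item\label{L2} Let $S$ be the set of $(z,r)$ with $\Phi_{z,r}\neq\Phi'_{z,r}$.
If $r+d(z,X)\geq R_0$ on $S$, then
\[
\|\alpha_\Phi(a)-\alpha_{\Phi'}(a)\|\leq\sum_{(z,r)\in S}f(r+d(z,X)).
\]
\item\label{L3} Let $X$ be a polynomial ball.
Then $\alpha_\Phi(a)\approx\alpha_{\Phi'}(a)$ if the interactions agree on $X^{+R_0}$, or if they differ only in terms of their bounded parts with $r\geq n$.
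\end{enumerate}
\end{lemma}

\begin{proof}
For a polynomial interaction, \eqref{eq:LR} is at most $e^{-\sqrt d}$ once $d$ exceeds a polynomial.
Averaging over the unitaries outside $X^{+r}$ now gives \ref{L1} for both kinds of interaction, and hence for concatenations and for evolutions between any two times.

By Duhamel's formula, the left-hand side of \ref{L2} is at most the time integral of the norms of the commutators of $a$ with evolved terms of $\Phi-\Phi'$.
Put $s=r+d(z,X)$.
If $r\geq s/3$, the term belongs to a bounded part, so its norm decreases rapidly in $s$.
Otherwise its support has distance at least $s/3$ from $X$, and we use \ref{L1}.
After enlarging $R_0$ and $f$, polynomial factors are absorbed because $s\geq n$.

The first case of \ref{L3} follows from \ref{L2}.
In the second case we may thus discard all terms centred outside $X^{+R_0}$.
The remaining differences have negligible total norm.
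\end{proof}

\section{States close to a product state}\label{sec:close}

The following result converts approximate solutions into exact ones.
We use it both with and without symmetry.

\begin{proposition}\label{prop:close}
Let $\phi=\psi_\Omega^\Phi$ with $\Phi$ tame, and suppose that $\sup_x\phi(e_x)$ is negligible.
Then there is a bounded interaction $\Theta$, all of whose non-zero terms have $r\geq n$, such that $\phi^\Theta=\psi_\Omega$.
Its bounds depend only on those in the hypothesis.
If $\phi$ is invariant, then $\Theta$ can be chosen symmetric.
\end{proposition}

\begin{proof}
Put $r_0=8R_0$, $r_{j+1}=r_j^{3/2}$ and $\phi_0=\phi$.
We construct skew-adjoint elements $K^j_x\in A_{B(x,3r_j)}$ with $\|K^j_x\|\leq r_j^{-5}$, indexed by the sites, and obtain $\phi_{j+1}$ from $\phi_j$ by running $\sum_xK^j_x$ for unit time.
Let $\delta_j=\sup_x\phi_j(e_x)^{1/2}$.

Suppose that $\phi_j=\psi_\Omega\circ\gamma$ has been constructed, where $\gamma$ is the evolution so far.
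Write $r=r_j$ and $\delta=\delta_j$, and let $\Psi$ be the GNS vector of $\phi_j$.
Below, $C$ denotes constants and $\eta$ denotes rapidly decreasing functions of $r$.
Both may change from line to line but are independent of $n$ and $j$.

The concatenation of $K^0,\dots,K^{j-1}$ satisfies \eqref{eq:LR} with $J\leq C$ and $\rho=6r^{2/3}$.
Together with Lemma \ref{lem:local}\ref{L1}, this shows that for $s\leq2r$ the maps $\gamma^{\pm1}$ send contractions in $A_{B(x,s)}$ to within $\eta$ of $A_{B(x,s+r/4)}$.
As $\psi_\Omega$ is a product state, it follows that
\begin{equation}\label{eq:cluster}
\|e_xe_y\Psi\|^2\leq\delta^4+\eta\qquad\text{if }d(x,y)>r.
\end{equation}

Let $E$ be the projection onto the product vector $\Omega$ on $B(x,2r)$.
Choose a positive contraction $Q_x\in A_{B(x,3r)}$ within $\eta$ of $\gamma^{-1}(E)$.
Since $\|bE\|=\|b\Omega\|$ for $b\in A_{B(x,2r)}$, we have
\begin{equation}\label{eq:Q}
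\|(1-Q_x)\Psi\|\leq\eta,\qquad\|aQ_x\|\leq\|a\Psi\|+\eta
\end{equation}
for all contractions $a\in A_{B(x,r)}$.
If $\phi_j$ is invariant, these conditions are preserved by averaging over the stabiliser of $x$ and by transport along its orbit.
In that case we arrange that $\beta_g(Q_x)=Q_{gx}$.

Define
\[
q_x=e_x\Big(\sum_{y\in B(x,r)}e_y\Big)^{-1},\qquad K^j_x=Q_xq_x-q_xQ_x,
\]
where $q_x$ is zero on the kernel of $e_x$.
In the invariant case $K^j$ is symmetric.
We have $q_x=q_xe_x$ and $0\leq q_x\leq1$, so \eqref{eq:Q} gives $\|q_xQ_x\|\leq\delta+\eta$.
Hence
\begin{equation}\label{eq:K}
\|K^j_x\|\leq2\delta+\eta,\qquad\|(K^j_x+q_x)\Psi\|\leq\|Q_xq_x\|\,\|e_x\Psi\|+\eta\leq\delta^2+\eta.
\end{equation}

Fix a site $y$ and let $K$ be the sum of the $K^j_x$ with $x\in B(y,3r)$.
By Taylor's formula, the evolution of $e_y$ under $K^j$ is $e_y+[e_y,K]$ up to an error of norm at most $Cr^4\delta^2+\eta$.
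The same bound holds for $\|Ke_y\Psi\|$.
By \eqref{eq:K},
\[
\phi_{j+1}(e_y)^{1/2}\leq\|D\Psi\|+Cr^4\delta^2+\eta,\qquad D=e_y\Big(1-\sum_{x\in B(y,3r)}q_x\Big).
\]
The operator $D$ is a function of the commuting projections $e_x$ with $x\in B(y,4r)$, and $\|D\|\leq Cr^2$.
Consider the joint eigenspace on which $e_x=1$ exactly for $x\in S$.
If $y\notin S$, then $D$ vanishes there.
If $y\in S$ and $S$ has diameter at most $r$, then $q_x=1/|S|$ for $x\in S$, and $D$ vanishes again.
Thus $D^2\leq Cr^4\sum e_xe_{x'}$, summed over the pairs in $B(y,4r)$ at distance greater than $r$.
With \eqref{eq:cluster} we obtain
\begin{equation}\label{eq:rec}
\delta_{j+1}\leq\max\{r_j^5\delta_j^2,\eta(r_j)\}.
\end{equation}

Choose a non-decreasing function $N$ tending to infinity with $\eta(r)\leq r^{-3N(r)/2}$ for large $r$.
By hypothesis $\delta_0\leq r_0^{-p_0}$, where $p_0\to\infty$ as $n\to\infty$.
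Put $p_{j+1}=\min\{p_j+1,N(r_j)\}$.
Then $p_j\to\infty$ as $n+j\to\infty$, and for large $n$ all $p_j$ are at least $13$.
Since $\frac23(2p-5)\geq p+1$ for $p\geq13$, \eqref{eq:rec} gives $\delta_j\leq r_j^{-p_j}$ inductively.
By \eqref{eq:K}, the required bound $\|K^j_x\|\leq r_j^{-5}$ holds at every step.
Moreover, $\|K^j_x\|$ decreases rapidly in $r_j$, uniformly in $n$.

Let $\Theta$ run $2^{j+1}K^j$ on consecutive time intervals of length $2^{-j-1}$.
As $2^{j+1}\leq r_j$, this is a bounded interaction.
Finally $\phi^\Theta(e_x)=\lim_j\phi_j(e_x)=0$ for all $x$, so $\phi^\Theta=\psi_\Omega$.
\end{proof}

\section{Gluing disentanglers}\label{sec:glue}

Fix an SPT state $\psi$, independent of $n$.
By \emph{adding scratch space} we mean stacking with one copy of $\bC^D$ for each $g\in G$, located at $g\cdot0$, in its first basis vector.
The dimension $D$ may depend on $n$.
The group permutes the copies, and antiunitary elements also act by complex conjugation.
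This is a trivial product state, and we keep the names $\psi$ and $\psi_\Omega$.

\begin{definition}
A \emph{disentangler} for $\psi$ is a polynomial interaction $\Phi$, possibly using scratch space, such that $\sup_x\psi^\Phi(e_x)$ is negligible.
\end{definition}

Disentanglers exist by Lemma \ref{lem:local}\ref{L3}: reverse an interaction that prepares $\psi$ and discard the terms with $r\geq n$.
Since $\psi$ and $\psi_\Omega$ are invariant, a translate of a disentangler by an element of $G$ is a disentangler with the same bounds.
We first show that a straight seam between two disentanglers can be cut.

\begin{lemma}\label{lem:wall}
Let $\Phi^+$ and $\Phi^-$ be disentanglers, and choose any Euclidean coordinates.
Let $\Phi_z=\Phi^+_z$ for $z_2>0$ and $\Phi_z=\Phi^-_z$ for $z_2<0$, with either choice for $z_2=0$.
For every sufficiently large polynomial $w$, after adding scratch space, there is a unitary $u$ supported in $[-w,w]^2$ with the following property.
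On $B(0,20w)$, the state $\psi^\Phi(u^*\cdot u)$ is negligibly close to a state that factorises over $\{x_1<0\}$, $\{x_1>0\}$ and the individual sites with $x_1=0$.
All bounds depend only on those for $\Phi^\pm$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:close} to $\psi^{\Phi^\pm}$, and append the resulting interactions to $\Phi^\pm$ at a common time.
This gives two tame interactions that take $\psi$ exactly to $\psi_\Omega$.
Combine them along the horizontal axis as in the statement, and let $\chi$ be the evolution of $\psi$.
By Lemma \ref{lem:local}\ref{L3}, $\chi\approx\psi^\Phi$ on polynomial balls, so it suffices to treat $\chi$.

Divide the plane into $X_0=[-w,w]^2$, the two cones
\[
X_\pm=\{x:\pm x_1>w,\ |x_2|\leq|x_1|\},
\]
and the remainder $Y=\{x:|x_2|>\max(w,|x_1|)\}$.
By Lemma \ref{lem:local}\ref{L2}, $\chi(e_x)$ decreases rapidly in $|x_2|$ on $Y$, uniformly in $n$.
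So $\sum_{x\in Y}\chi(e_x)$ is negligible.
Project the GNS vector of the pure state $\chi$ onto the common kernel of the $e_x$ with $x\in Y$.
This shows that $\chi\approx\chi'\otimes\psi_\Omega|_{A_Y}$ in norm, where $\chi'$ is a pure state on $X_-\cup X_0\cup X_+$.

The state $\chi$ is obtained from $\psi_\Omega$ by a tame interaction.
Delete from it all terms for which $B(z,r)$ meets the vertical axis.
For such terms
\[
r+d(z,X_-\cup X_+)\geq\max\{w,r,|z_1|,|z_2|/\sqrt2\}.
\]
By Lemma \ref{lem:local}\ref{L2}, the deletion changes the state on $X_-\cup X_+$ negligibly in norm, and it makes this state a product.
Writing $\chi'_{-+}$, $\chi'_-$ and $\chi'_+$ for the restrictions of $\chi'$, we get
\begin{equation}\label{eq:split}
\chi'_{-+}\approx\chi'_-\otimes\chi'_+.
\end{equation}

Restrictions of a pure state to tensor factors are factor states, and $\chi'_{-+}$ is of type I because $A_{X_0}$ is a matrix algebra.
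Factor states at distance less than $2$ are quasi-equivalent.
So $\chi'_-\otimes\chi'_+$ is of type I, and hence so are $\chi'_-$ and $\chi'_+$.
The GNS space of $\chi'$ therefore factorises as $\cK_-\otimes\cH_{X_0}\otimes\cK_+$.
Let $\Psi$ be the GNS vector, with reduced density matrices $\rho_{-+}$ and $\rho_\pm$.
By \eqref{eq:split}, $\rho_{-+}\approx\rho_-\otimes\rho_+$ in trace norm.

Let $D$ bound the dimension of the Hilbert space of every square of side $2w$.
The rank of $\rho_{-+}$ is at most $D$.
Thus the $D$ largest eigenvalues of $\rho_-\otimes\rho_+$ have sum $\approx1$, and the same follows for each of $\rho_\pm$.
So $\rho_\pm$ are negligibly close to density matrices of rank at most $D$, which have purifications $\xi_\pm\in\cK_\pm\otimes\bC^D$.

Now add scratch space of dimension $D$.
Use for $\xi_\pm$ a copy of $\bC^D$ located in $X_0\cap\{\pm x_1>0\}$.
The vector $\xi_-\otimes\Omega_{X_0}\otimes\xi_+$ and the vector $\Psi$, tensored with the two scratch vectors, have negligibly close reduced states on $\cK_-\otimes\cK_+$.
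By Uhlmann's theorem \cite{Uh}, the fidelity of these states is the largest overlap that can be achieved with a unitary $u$ on $\cH_{X_0}\otimes\bC^D\otimes\bC^D$.
An optimal $u$ is as required.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $(\Phi^y)_{y\in\bR^2}$ be disentanglers with common bounds.
After adding scratch space, there are a polynomial $W$ and a disentangler $\Phi$ such that $\Phi_z=\Phi^z_z$ whenever all $\Phi^y$ with $y\in B(z,W)$ agree on $B(z,W)$.
For the given state and spin system, $W$, the new scratch space and the bounds for $\Phi$ depend only on the common bounds.
\end{proposition}

\begin{proof}
Choose a polynomial $w$ large enough for Lemma \ref{lem:wall}, and larger than the radius $R_0$ for the preparation of $\psi$ followed by any interaction with the given bounds.
Put $\lambda=100w$ and tile the plane by the half-open squares of the grid $\lambda\bZ^2$.
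We call the edges of the grid \emph{walls}, and the half-open squares of side $\lambda$ centred at its vertices \emph{islands}.
The interaction $\Phi$ has three stages.

In the first stage we run $\Phi'_z=\Phi^y_z$, where $y$ is the centre of the tile containing $z$.
By Lemma \ref{lem:local}\ref{L3}, $\psi^{\Phi'}(e_x)\approx0$ whenever $\Phi'$ agrees with a single $\Phi^y$ on $B(x,w)$.
In particular this holds at distance greater than $w$ from the walls.

In the second stage we apply a unitary at the midpoint $v$ of each wall.
If $\Phi'$ agrees with a single $\Phi^y$ on $B(v,\lambda)$, this is the identity.
Otherwise it is the unitary of Lemma \ref{lem:wall} for the two adjacent tiles.
Let $\phi$ be the resulting state.
In both cases, on $B(v,20w)$ it is negligibly close to a state that factorises across the perpendicular bisector of the wall.

Fix an island $I$, and let $\tilde\phi$ be the tensor product of the restrictions of $\phi$ to $I$ and to its complement.
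We claim that $\tilde\phi\approx\phi$ on every ball $X$ of radius $4w$.
We may assume that $X$ contains a point $y\in\partial I$.
The distance from $y$ to the union of the walls is its distance to the midpoint $v$ of a side of $I$ containing $y$.
The point $v$ is also the midpoint of a wall.
If $d(y,v)\leq12w$, then $X\subset B(v,20w)$, and the claim follows from the second stage.
Otherwise $X$ has distance greater than $4w$ from the walls, so $\phi\approx\psi_\Omega$ on $X$ by \eqref{eq:fid}, and the claim follows too.

Write $\phi=\psi_\Omega\circ\gamma$, where $\gamma$ is the evolution so far, and put $p_x=\gamma^{-1}(e_x)$.
Then $\phi(p_x)=0$.
For $r\geq w$, the projection $p_x$ is within $f(r)$ of a contraction in $A_{B(x,r+3w)}$.
By the claim, $\tilde\phi(p_x)$ is negligible for all $x$.
If $d(x,I)\geq5w$, then also $\tilde\phi(p_x)\leq2f(d(x,I)-4w)$.
Hence $\sum_x\tilde\phi(p_x)$ is negligible, and \eqref{eq:fid} gives $\tilde\phi\approx\phi$ in norm.

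Write the GNS space of the pure state $\phi$ as $\cH_I\otimes\cK$, with GNS vector $\Psi$.
There $\tilde\phi$ has a density matrix $\rho_I\otimes\rho'$, and
\[
1\approx\langle\Psi,(\rho_I\otimes\rho')\Psi\rangle\leq\|\rho_I\|.
\]
So $\rho_I$ is negligibly close to a pure state.
In the third stage we rotate this pure state to $\Omega_I$ by a unitary on $I$.
If $\Phi'$ agrees with a single $\Phi^y$ within distance $2\lambda$ of the centre of $I$, then already $\phi\approx\psi_\Omega$ on $I$, and we use the identity.

Write each non-trivial unitary of the last two stages as the exponential of a skew-adjoint element of norm at most $\pi$, indexed by a point of $G$ nearest to its centre.
Then $\Phi$ is a disentangler, and it has the stated property with $W=10\lambda$.
\end{proof}

\section{Existence and uniqueness}\label{sec:exist}

\subsection{Nets and a Rokhlin lemma}

A map between sets of configurations on lattices has \emph{range} $R$ if its value at $x$ depends only on the input in $B(x,R)$.

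\begin{definition}
Let $P$ be a lattice containing $G$, independent of $n$.
Let $(S_x)_{x\in P}$ be non-empty finite sets, with an action of $G$ on their disjoint union that covers the action on $P$.
A \emph{configuration space} is a $G$-invariant set $\cX\subset\prod_xS_x$ that admits a retraction $\ret:\prod_xS_x\to\cX$ of polynomial range.
The retraction need not be equivariant.
\end{definition}

We may enlarge $P$ by using one-point sets $S_x$.
Products of configuration spaces are configuration spaces.

Put $m=21^2$ and let $L\geq n$ be polynomial.
Given $M:G\to\{0,\dots,m\}$, we call $x$ a \emph{marker} of \emph{colour} $M(x)$ if $M(x)\neq0$.
The space $\cN_L$ of \emph{nets} consists of those $M$ for which
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item distinct markers have distance greater than $L$,
\item distinct markers at distance at most $10L$ have different colours,
\item every point of $G$ is within distance $L$ of a marker.
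\end{enumerate}
Every point of the plane is then within $2L$ of a marker.

The \emph{greedy rule} at $x$ does nothing if there is a marker within distance $L$.
Otherwise it makes $x$ a marker, with the least colour not used within distance $10L$.
Comparing areas shows that such a colour exists when (N1) holds.

The set $\cN_L$ is a configuration space.
Indeed, partition $G$ into polynomially many classes so that distinct points of one class are more than $10L$ apart.
To retract, erase all markers involved in a violation of (N1) or (N2), and then apply the greedy rule to one class after another.

This retraction is not equivariant.
The next lemma, our substitute for the Rokhlin property, produces nets equivariantly at the price of a small probability of failure.
Its proof is the standard analysis of the random greedy algorithm; cf.\ \cite{NO}.

\begin{lemma}\label{lem:rokhlin}
Let $\xi$ be uniformly distributed in $\{1,\dots,2^n\}^G$.
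There is an equivariant map $F:\{1,\dots,2^n\}^G\to\{0,\dots,m\}^G$ of polynomial range such that, for every polynomial ball, $F\xi$ agrees on that ball with an element of $\cN_L$ outside an event of negligible probability.
\end{lemma}

\begin{proof}
Write $\xi_x=\lceil2^nu_x\rceil$ with $u_x$ independent and uniform in $(0,1)$.
Join two points of $G$ if their distance is at most $10L$, and let $D\geq n$ be a polynomial bound for the degrees.
The probability that $u$ decreases along some path of $\ell$ steps starting at $x$ is at most $D^\ell/\ell!$.
So almost surely there is no infinite decreasing path, and applying the greedy rule in increasing order of $u$ defines a net $M(u)$.

Take $\ell=6D$, so that $D^\ell/\ell!\leq2^{-\ell}$.
If $\xi$ is injective on $B(x,10L\ell)$, run the greedy rule on this ball in increasing order of $\xi$, and let $(F\xi)_x$ be the outcome at $x$.
Otherwise put $(F\xi)_x=0$.
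Then $(F\xi)_x=M(u)_x$ unless there is a tie in the ball or a decreasing path of $\ell$ steps from $x$.
Both events have negligible probability, and a union bound finishes the proof.
\end{proof}

\subsection{Covariant families}

\begin{definition}
A \emph{covariant family} for $\psi$ over a configuration space $\cX$ is a family of disentanglers $\Phi(\zeta)$, $\zeta\in\cX$, with common bounds and common scratch space, such that
\[
\beta_g(\Phi_{z,r}(\zeta))=\Phi_{gz,r}(g\zeta),
\]
and such that $\Phi_z(\zeta)$ depends only on $\zeta$ within a polynomial distance of $z$.
\end{definition}

Covariant families pull back along equivariant maps of polynomial range.
The following theorem plays the role of the existence and uniqueness results in \cite[Section 3]{GS}.

\begin{theorem}\label{thm:exist}
Let $\psi$ be an SPT state.
\begin{enumerate}
\item\label{E1} There is a covariant family for $\psi$ over some $\cN_L$.
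\item\label{E2} Let $\Phi^0$ and $\Phi^1$ be covariant families for $\psi$ over $\cX$.
Then there is a covariant family $\Phi$ over some $\cX\times\cN_L\times\{0,1\}^G$ such that $\Phi(\zeta,M,b)=\Phi^i(\zeta)$ whenever $b$ is constantly equal to $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove both parts together; for \ref{E1}, ignore $\zeta$ and $b$ and put $R=0$.
In \ref{E2}, let $R$ bound the range of dependence of $\Phi^0$ and $\Phi^1$.

Let $\cD_0$ be the set of all disentanglers with certain fixed bounds, chosen so that $\cD_0$ is non-empty and contains all $\Phi^i(\zeta)$.
Applying Proposition \ref{prop:glue} $m$ times, we get $G$-invariant sets $\cD_0\subset\dots\subset\cD_m$ of disentanglers with common bounds, and a polynomial $W$, such that families in $\cD_{j-1}$ can be glued in $\cD_j$ with radius $W$.
Each step adds one layer of scratch space.
Choose a polynomial $L\geq3mW$ that exceeds the radius $R_0$ for $\cD_m$, and put $\rho_j=3L+3(m-j)W\leq4L$.

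By induction on $j$, we assign to each marker $x$ of colour $j$ an element $\Psi^x\in\cD_j$.
It will depend equivariantly, and only, on $x$ and the configuration in $B(x,10jL+R)$.
We require that
\begin{equation}\label{eq:agree}
\Psi^x\text{ and }\Psi^y\text{ agree on }B(x,\rho_j)\cap B(y,\rho_j)
\end{equation}
for all markers $x,y$ of colour at most $j$.
This is vacuous for distinct markers of the same colour and for markers more than $10L$ apart.
Since $G$ acts freely on itself, it suffices to make all choices for $x=1$ and each local pattern, and to transport them.

Suppose first that $b$ is constantly $i$ on $B(x,10jL)$.
Choose $\tilde\zeta\in\cX$ extending the pattern of $\zeta$ on $B(x,4L+R)$, and put $\Psi^x=\Phi^i(\tilde\zeta)$.
This agrees with $\Phi^i(\zeta)$ on $B(x,4L)$.
Every marker of lower colour within $10L$ of $x$ also falls under this case, so \eqref{eq:agree} holds.

Otherwise let $Y$ be the set of markers of lower colour within $10L$ of $x$.
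If $Y$ is empty, take any $\Psi^x\in\cD_0$.
If not, choose for each $p\in\bR^2$ a nearest point $y(p)\in Y$, and let $\Psi^x$ be obtained by gluing the family $(\Psi^{y(p)})_p$.
Let $y\in Y$, $z\in B(y,\rho_j)$ and $p\in B(z,W)$.
Then $d(p,y(p))\leq\rho_j+W$, so $B(z,W)$ lies in both $B(y(p),\rho_{j-1})$ and $B(y,\rho_{j-1})$.
By induction $\Psi^{y(p)}$ agrees with $\Psi^y$ on $B(z,W)$.
Hence $\Psi^x_z=\Psi^y_z$, which proves \eqref{eq:agree}.

Finally put $\Phi_z=\Psi^x_z$ for any marker $x$ within $3L$ of $z$.
This is well defined by \eqref{eq:agree}, equivariant and of polynomial range.
On each ball of radius $L$ it agrees with a single $\Psi^x$, so it is a disentangler by Lemma \ref{lem:local}\ref{L3}.
For constant $b$ only the first case occurs, which gives \ref{E2}.
\end{proof}

\section{The anomaly and cohomology vanishing}\label{sec:coh}

This section involves no quantum states.
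Let $\cX$ be a configuration space on $P$.
A \emph{$p$-chain of range $R$} is a family of functions $a_\bx:\cX\to\bT$, indexed by $\bx=(x_0,\dots,x_p)\in P^{p+1}$, such that $a_\bx$ depends only on the configuration in $B(x_0,R)$ and vanishes if $\bx$ has diameter greater than $R$.
The chains of finite range form a complex $C_\bullet$ under the simplicial boundary $\partial$.
The group acts by $(ga)_{g\bx}(g\zeta)=\tau(g)a_\bx(\zeta)$.

A \emph{move} is a pair $(\zeta,\zeta')$ in $\cX$ differing at finitely many points.
It is \emph{polynomial} if these lie in a polynomial ball.
For $a\in C_0$ we define a function on moves by
\[
\Delta a(\zeta,\zeta')=\sum_x\big(a_x(\zeta)-a_x(\zeta')\big).
\]
Then $\Delta\partial=0$.
We call the elements of $Z=\Delta C_0$ \emph{cocycles}, and say that $\Delta a$ has range $R$ if $a$ does.

\begin{lemma}\label{lem:homology}
The complex $\dots\to C_1\to C_0\to Z\to0$ is exact except at $C_2$, where its homology is the $G$-module $\bT^\epsilon$.
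If $R\geq1$ is at least the range of the retraction, every null-homologous cycle of degree $p$ and range $R$ bounds a chain of range $CR$, where $C$ depends only on $p$ and $P$.
\end{lemma}

\begin{proof}
The chains that do not depend on $\zeta$ form the coarse chain complex of $P$ with coefficients in $\bT$; see \cite{Ro}.
The acyclic carrier theorem gives a homotopy equivalence between this complex and the locally finite cellular complex of the square grid.
All the maps and homotopies involved send a generator into a bounded neighbourhood of its bounding rectangle.
So the homology of the constant chains is the locally finite homology of the plane, namely $\bT$ in degree $2$, and fillings have linearly bounded range.
An element $g$ acts on this homology by $\tau(g)\det(g)$.

Fix $\zeta_*\in\cX$ and an enumeration $y_1,y_2,\dots$ of $P$.
Let $\zeta^{(i)}$ be the retraction of the configuration that equals $\zeta$ on $y_1,\dots,y_i$ and $\zeta_*$ elsewhere.
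Then $\zeta^{(0)}=\zeta_*$, and $\zeta^{(i)}$ eventually equals $\zeta$ on each ball.
The configurations $\zeta^{(i)}$ and $\zeta^{(i-1)}$ differ only within $R$ of $y_i$.
For a chain $a$ and a cocycle $c$, put
\[
(sa)_{(y_i,\bx)}(\zeta)=a_\bx(\zeta^{(i)})-a_\bx(\zeta^{(i-1)}),\qquad(sc)_{y_i}(\zeta)=c(\zeta^{(i)},\zeta^{(i-1)}).
\]
The map $s$ multiplies ranges by at most a constant.
Let $\ev a$ be the constant chain $a(\zeta_*)$.
Summing the telescoping series in $i$ gives
\[
\partial s+s\partial=1-\ev\quad\text{on }C_p,\ p\geq1,\qquad\partial s+s\Delta=1-\ev\quad\text{on }C_0.
\]
Since $\ev$ is a chain map retracting onto the constant chains, the lemma follows.
\end{proof}

Applying $\Delta$ to the last identity shows that
\begin{equation}\label{eq:Ds}
\Delta sc=c,\qquad c\in Z.
\end{equation}
This also holds with real coefficients.

\begin{definition}
The \emph{anomaly} $o:Z^G\to H^3(G,\bT^\epsilon)$ is the iterated connecting homomorphism of the exact sequence
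\[
0\to\bT^\epsilon\to C_2/\partial C_3\to C_1\to C_0\to Z\to0.
\]
\end{definition}

Explicitly, let $d$ be the homogeneous group coboundary.
Choose equivariant maps $a_p:G^{p+1}\to C_p$, for $p=0,1,2$, with
\begin{equation}\label{eq:descent}
\Delta a_0=c,\qquad\partial a_{p+1}=da_p.
\end{equation}
The values of $da_2$ are $2$-cycles, and their homology classes form a $3$-cocycle representing $o(c)$.
By naturality, the anomaly is unchanged by enlarging $P$ and by pulling back along equivariant maps of finite range.

The next proposition is the analogue of the cohomology vanishing that the Rokhlin property forces in \cite[Section 5]{GS}.

\begin{proposition}\label{prop:vanish}
Let $c\in Z^G$ have polynomial range and $o(c)=0$.
Then, for some polynomial $L$, the pullback of $c$ to $\cX\times\cN_L$ is $\Delta\mu$, where $\mu$ is an invariant $0$-chain of polynomial range supported on $G\subset P$.
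\end{proposition}

\begin{proof}
The action of $G$ on $G^{p+1}$ is free, so we can solve \eqref{eq:descent} on orbit representatives, with the control on ranges given by Lemma \ref{lem:homology}.
As $o(c)=0$, we can change $a_2$ by constant cycles so that all values of $da_2$ are boundaries.
There is no higher homology, so we can continue to solve \eqref{eq:descent} up to $a_m$.
Let $L\geq n$ be a polynomial bound for the ranges of all values of $a_0,\dots,a_m$.

For $M\in\cN_L$ and $x\in P$, let $\pi(x)$ be the nearest marker, with ties broken by colour.
If $\bx$ has diameter at most $L$, then distinct entries of $(\pi(x_0),\dots,\pi(x_p))$ have distinct colours.
Let $\varrho(\bx)$ be zero if this tuple has a repeated entry.
Otherwise let it be the tuple sorted by colour, times the sign of the sorting permutation.
This is a simplicial map followed by the usual passage from ordered to oriented simplices, so it commutes with $\partial$.
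It induces an equivariant map $\varrho$ from chains of range $L$ over $\cX$ to chains of range $O(L)$ over $\cX\times\cN_L$, supported on tuples in $G$.

Since there are only $m$ colours, $\varrho a_m=0$.
For a $0$-chain $a$ we have $\varrho a-a=\partial\sum_xa_x\,(x,\pi(x))$, so $\Delta\varrho a_0=c$.

On equivariant cochains with values in chains supported on tuples in $G$, define
\[
(hb)(g_1,\dots,g_q)_\bx=b(x_0,g_1,\dots,g_q)_\bx.
\]
This preserves equivariance and ranges, and $dh+hd=1$ in positive cochain degrees.
Put $b_m=0$ and $b_{p-1}=\varrho a_{p-1}-\partial hb_p$.
Then $\partial b_p=\partial\varrho a_p$ for $p\geq1$, and $db_p=0$ implies
\[
db_{p-1}=\partial\varrho a_p-\partial b_p=0.
\]
Thus $db_0=0$, which means that $b_0$ is constant with an invariant value $\mu$.
It satisfies $\Delta\mu=\Delta\varrho a_0=c$.
\end{proof}

The functions on moves that arise from quantum states are only approximately cocycles.
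For such functions we write $c\approx c'$ if they are negligibly close on polynomial moves.

\begin{lemma}\label{lem:round}
Let $c$ be a $\bT$-valued function on moves with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{Ra} $c(g\zeta,g\zeta')=\tau(g)c(\zeta,\zeta')$.
\item\label{Rb} $c(\zeta,\zeta')+c(\zeta',\zeta'')\approx c(\zeta,\zeta'')$ if the three configurations agree outside a polynomial ball.
\item\label{Rc} There is a polynomial $R_1$ such that $c$ takes negligibly close values on any two moves that are confined to a polynomial ball $B$ and have the same restriction to $B^{+R_1}$.
\end{enumerate}
Then $c\approx\bar c$ for some $\bar c\in Z^G$ of polynomial range.
Any two such cocycles have the same anomaly for large $n$.
\end{lemma}

\begin{proof}
By \ref{Rc}, the value $c(\zeta^{(i)},\zeta^{(i-1)})$ depends, up to a negligible error, only on $\zeta$ in a polynomial ball around $y_i$.
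Fixing an extension of each pattern on this ball gives a $0$-chain $a$ of polynomial range with $a_{y_i}(\zeta)\approx c(\zeta^{(i)},\zeta^{(i-1)})$.

Let $(\zeta,\zeta')$ be a move confined to a polynomial ball $B$, and put $t_i=c(\zeta^{(i)},\zeta'^{(i)})$.
Let $B'\supset B$ be a sufficiently large concentric polynomial ball.
If $y_i\in B'$, then \ref{Rb} gives
\[
t_i-t_{i-1}\approx a_{y_i}(\zeta)-a_{y_i}(\zeta').
\]
Along a run of consecutive indices with $y_i\notin B'$, the right-hand side vanishes, and the total change of $t_i$ is negligible by \ref{Rc}.
There are polynomially many indices of the first kind and polynomially many runs.
Since $t_0\approx0$ and $t_i\approx c(\zeta,\zeta')$ for large $i$, we get $c\approx\Delta a$.

By \ref{Ra}, the cocycles $b_g=g\Delta a-\Delta a$ satisfy $b_g\approx0$, uniformly in $g$.
So $sb_g$ lifts to a real $0$-chain $u_g$ with negligible values and polynomial range, and $\Delta u_g$ lifts $b_g$ by \eqref{eq:Ds}.
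The real cocycle
\[
\Delta u_{hg}-h\Delta u_g-\Delta u_h
\]
is integer-valued and negligible on polynomial moves.
Hence $s$ annihilates it, and it vanishes by \eqref{eq:Ds}.
Let $u$ be the average of the $u_g$ with respect to a left invariant mean on $G$.
Then $\Delta u=h\Delta u+\Delta u_h$, so $\bar c=\Delta a+\Delta u$, read modulo $\bZ$, is invariant and $\bar c\approx c$.

Finally, let $b\in Z^G$ have polynomial range and $b\approx0$.
The same argument lifts $b$ to an invariant real cocycle.
So $b$ is divisible in $Z^G$ by every positive integer, and $o(b)=0$ because $H^3(G,\bT^\epsilon)$ has finite exponent.
\end{proof}

\section{Classification}\label{sec:class}

Let $\Phi$ be a covariant family for $\psi$ over $\cX$.
We write $U_B(\zeta)$, $\alpha_\zeta$ and $\psi^\zeta$ for the objects associated with $\Phi(\zeta)$.
For a move $(\zeta,\zeta')$, put
\[
V(\zeta,\zeta')=\lim_BU_B(\zeta')^*U_B(\zeta).
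\]
The limit exists in norm.
It is the final value of the solution of
\begin{equation}\label{eq:V}
\dot V=\alpha_{\zeta',t}\Big(\sum_{z,r}\big(\Phi_{z,r}(\zeta)-\Phi_{z,r}(\zeta')\big)(t)\Big)V,\qquad V(0)=1,
\end{equation}
where the sum is finite and $\alpha_{\zeta',t}$ is the evolution up to time $t$.
Let $2\pi c_\Phi(\zeta,\zeta')$ be the argument of $\psi(V(\zeta,\zeta'))$, taken to be zero if this number vanishes.

\begin{lemma}\label{lem:phase}
On polynomial moves, $\psi(V(\zeta,\zeta'))\approx\exp(2\pi ic_\Phi(\zeta,\zeta'))$.
The function $c_\Phi$ satisfies the hypotheses of Lemma \ref{lem:round}.
\end{lemma}

\begin{proof}
By \eqref{eq:V} and Lemma \ref{lem:local}\ref{L3}, there is a polynomial $R$ such that
\begin{equation}\label{eq:Vloc}
V(\zeta,\zeta')\approx U_{B'}(\zeta')^*U_{B'}(\zeta)
\end{equation}
whenever the move is confined to a polynomial ball $B$ and $B'\supset B^{+R}$.
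Put $V=V(\zeta,\zeta')$ and $Y=\alpha_{\zeta'}^{-1}(V)$.
Then $\psi^\zeta=\psi^{\zeta'}(Y^*\cdot Y)$.
By Lemma \ref{lem:local}\ref{L1}, $Y\approx Y_0$ for a contraction $Y_0$ supported in a polynomial ball.
On that ball, $\psi^\zeta\approx\psi_\Omega\approx\psi^{\zeta'}$ by \eqref{eq:fid}.
If $E$ is the projection onto its product vector, then
\[
1\approx\psi^\zeta(E)\approx\psi_\Omega(Y_0^*EY_0)=|\psi_\Omega(Y_0)|^2\approx|\psi^{\zeta'}(Y)|^2=|\psi(V)|^2.
\]
This proves the first assertion.
It also shows that $V\Psi\approx\psi(V)\Psi$ for the GNS vector $\Psi$ of $\psi$.
Property \ref{Rb} now follows from $V(\zeta,\zeta'')=V(\zeta',\zeta'')V(\zeta,\zeta')$.
Property \ref{Rc} follows from \eqref{eq:Vloc}, and \ref{Ra} from covariance and the invariance of $\psi$.
\end{proof}

Lemma \ref{lem:round} thus assigns to $\Phi$ a sequence of classes $o(\bar c_\Phi)$, indexed by $n$ and well defined up to finitely many terms.

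\begin{proposition}\label{prop:index}
This sequence is eventually constant, and its eventual value $\ind(\psi)$ does not depend on the covariant family.
This defines a homomorphism $\ind:\SPT(G,\tau)\to H^3(G,\bT^\epsilon)$.
\end{proposition}

\begin{proof}
A covariant family exists by Theorem \ref{thm:exist}\ref{E1}.
Given two families, pull them back to the product $\cX$ of their configuration spaces and use both scratch spaces.
By Theorem \ref{thm:exist}\ref{E2}, their pullbacks to $\cX\times\cN_L$ are also pullbacks of a single family.
By naturality of the anomaly, the two sequences agree for large $n$.
Replacing $n$ by $n+1$ in a covariant family gives another one, so the sequence is eventually constant.

Appending a symmetric interaction that does not depend on $\zeta$ leaves $V$ unchanged.
Hence the index does not depend on the reference state $\psi_\Omega$.
Stacking two families adds their functions $c_\Phi$, up to negligible errors, so the index is additive.
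A trivial product state has index zero, as the zero family shows.
Invariance under sitewise equivariant unitaries is clear.

Finally, let $\Theta$ be symmetric and let $\Phi$ be a covariant family for $\psi^\Theta$.
Let $\Theta_n$ consist of the terms of $\Theta$ with $r<n$.
By Lemma \ref{lem:local}\ref{L3}, running $\Theta_n$ and then $\Phi(\zeta)$ is a covariant family for $\psi$.
It replaces $V$ by $\alpha_{\Theta_n}(V)$, and $\psi(\alpha_{\Theta_n}(V))\approx\psi^\Theta(V)$ on polynomial moves by \eqref{eq:Vloc}.
So $\ind(\psi)=\ind(\psi^\Theta)$.
\end{proof}

We now carry out the Rokhlin averaging.

\begin{theorem}\label{thm:kernel}
An SPT state with index zero is stably equivalent to a trivial product state.
\end{theorem}

\begin{proof}
Take a covariant family $\Phi$ over $\cN_L$.
By Proposition \ref{prop:vanish}, after pulling back to some $\cX=\cN_L\times\cN_{L'}$, we have $c_\Phi\approx\Delta\mu$ for an invariant chain $\mu$ of polynomial range supported on $G$.
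Lift $\mu_1$ to a function $\tilde\mu_1$ with values in $[0,1)$, and put $\tilde\mu_g(g\zeta)=\tau(g)\tilde\mu_1(\zeta)$.
Append to $\Phi(\zeta)$ the scalar terms $-2\pi i\tilde\mu_z(\zeta)$, run for unit time.
The family remains covariant, and now
\begin{equation}\label{eq:one}
\psi(V(\zeta,\zeta'))\approx1\qquad\text{on polynomial moves.}
\end{equation}
The term $\Phi_z(\zeta)$ is a function of the pattern of $\zeta$ on a ball around $z$.
We extend it by zero to patterns that do not occur in $\cX$.

For every $g\in G$, add a register $\ell^2(\{1,\dots,2^n\})$ at $g\cdot0$, with $G$ acting as on scratch space.
The uniform superpositions define a trivial product state $\psi_+$.
Let $F$ be the pair of maps given by Lemma \ref{lem:rokhlin} for $L$ and $L'$.
Define
\[
\widehat\Phi_{z,r}=\sum_\xi\Phi_{z,r}(F\xi)\otimes E_\xi.
\]
Here $\xi$ runs over the patterns on a polynomial ball around $z$ that determines $\Phi_z(F\xi)$, and $E_\xi$ is the corresponding diagonal projection of the registers.
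This is a symmetric polynomial interaction.
So $\phi=(\psi\otimes\psi_+)^{\widehat\Phi}$ is invariant and stably equivalent to $\psi$.
The truncated evolutions of $\widehat\Phi$ are
\[
\widehat U_B=\sum_\xi U_B(F\xi)\otimes E_\xi.
\]

Let $\xi$ be uniformly distributed and put $\zeta=\ret(F\xi)\in\cX$.
By Lemma \ref{lem:rokhlin}, for any polynomial ball $B$ we have $U_B(F\xi)=U_B(\zeta)$ outside an event of negligible probability.
Let $e_x$ refer to the system without the registers.
Taking $B$ large around $x$, we find
\[
\phi(e_x)\approx\mathbb E\,\psi\big(U_B(F\xi)^*e_xU_B(F\xi)\big)\approx\mathbb E\,\psi^\zeta(e_x)\approx0.
\]

Next let $\Pi_g$ be the projection onto the uniform superposition in register $g$.
All its matrix entries equal $2^{-n}$.
Let $\xi'$ be obtained from $\xi$ by resampling the coordinate $g$, and put $\zeta'=\ret(F\xi')$.
Then $(\zeta,\zeta')$ is a polynomial move.
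Taking $B$ large around $g$ and using \eqref{eq:Vloc} and \eqref{eq:one}, we find
\[
\phi(\Pi_g)\approx\mathbb E\,\psi\big(U_B(F\xi')^*U_B(F\xi)\big)\approx\mathbb E\,\psi(V(\zeta,\zeta'))\approx1.
\]

Thus $\phi$ satisfies the hypotheses of Proposition \ref{prop:close} with reference state $\psi_\Omega\otimes\psi_+$.
For one sufficiently large $n$, a symmetric interaction takes $\phi$ exactly to this trivial product state.
\end{proof}

\section{States realizing cohomology classes}\label{sec:range}

Fix a locally finite $G$-invariant triangulation of the plane, with a $G$-invariant ordering of the vertices of each simplex that is compatible with faces.
Iterated barycentric subdivisions of the Voronoi tessellation of an orbit give such triangulations with arbitrarily small mesh.
Let $\varepsilon_t=\pm1$ be the orientation of the ordered triangle $t$, so that $\Gamma=\sum_t\varepsilon_tt$ is the fundamental cycle and $g\Gamma=\det(g)\Gamma$.

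Choose $R$ so that $S_v=\{g\in G:d(g\cdot0,v)\leq R\}$ is non-empty for every vertex $v$.
Left multiplication gives a free action of $G$ on the disjoint union of these sets.
Let $\cX=\prod_vS_v$, and consider the spin system $\cH_v=\ell^2(S_v)$, where $G$ permutes the standard bases.
Let $\psi_\Omega$ be the product of the uniform superpositions.

Let $\nu:G^4\to\bT^\epsilon$ be a homogeneous $3$-cocycle.
Following \cite{CGLW}, let $\psi_\nu$ be obtained from $\psi_\Omega$ by applying, for each triangle $t=(v_0,v_1,v_2)$, the diagonal gate
\[
\sigma\longmapsto\exp\big(2\pi i\,\varepsilon_t\,\nu(1,\sigma_{v_0},\sigma_{v_1},\sigma_{v_2})\big).
\]

\begin{proposition}\label{prop:model}
The state $\psi_\nu$ is an SPT state, and $\ind(\psi_\nu)=\pm[\nu]$ with a sign independent of $\nu$.
\end{proposition}

\begin{proof}
For $p=0,1,2$, let $\nu_p(g_0,\dots,g_p)$ be the simplicial $(2-p)$-cochain, depending on $\zeta\in\cX$, given by
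\[
(v_0,\dots,v_{2-p})\longmapsto\nu(g_0,\dots,g_p,\zeta_{v_0},\dots,\zeta_{v_{2-p}}).
\]
With $\delta$ the simplicial coboundary, the cocycle identity says that $d\nu_p=\pm\delta\nu_{p+1}$ for $p=0,1$, and that $d\nu_2$ is the constant $-\nu$.
The cap products $a_p=\pm\Gamma\cap\nu_p$ are equivariant maps $G^{p+1}\to C_p$, because $\det(g)\epsilon(g)=\tau(g)$.
Take the plus sign for $a_0$.
Since $\partial(\Gamma\cap\,\cdot\,)=\pm\Gamma\cap\delta(\,\cdot\,)$, the other signs can be chosen so that $\partial a_{p+1}=da_p$.
So $c=\Delta a_0(g)$ is independent of $g$ and hence invariant, and $o(c)=\pm[\nu]$.

The automorphism defined by the gates acts on local matrix units through phases that are determined by $c$.
It therefore commutes with every $\beta_g$, and $\psi_\nu$ is invariant.

It remains to find a covariant family with $c_\Phi=c$.
For $\sigma,\zeta\in\cX$ and a finite set $Y$ of vertices, let $\zeta^{\sigma,Y}$ equal $\sigma$ on $Y$ and $\zeta$ elsewhere.
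As in the Hammersley--Clifford theorem \cite{Gr}, put
\[
\mu_X(\sigma;\zeta)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}c(\zeta^{\sigma,Y},\zeta)
\]
for finite non-empty $X$.
Since $c$ is a sum of terms that each involve one triangle, $\mu_X$ vanishes unless $X$ is a simplex.
It depends only on $\sigma|_X$ and on $\zeta$ near $X$.
By M\"obius inversion,
\begin{equation}\label{eq:mobius}
\sum_X\mu_X(\sigma;\zeta)=c(\sigma,\zeta)
\end{equation}
whenever $(\sigma,\zeta)$ is a move.
For fixed $\zeta$, such $\sigma$ are dense in $\cX$.

As $G$ acts freely on the local data, we can choose real lifts $\tilde\mu_X$, bounded by $1$ and with the same dependence, such that $\tilde\mu_{gX}(g\sigma;g\zeta)=\tau(g)\tilde\mu_X(\sigma;\zeta)$.
Let $\Phi(\zeta)$ run the diagonal terms $-2\pi i\tilde\mu_X(\,\cdot\,;\zeta)$ for unit time.
By \eqref{eq:mobius} and density, the functions $\mu_X(\,\cdot\,;\zeta)$ define the cocycle $c$, so $\Phi(\zeta)$ exactly undoes the gates.
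It is thus a covariant family for $\psi_\nu$.
Again by \eqref{eq:mobius} and density, $V(\zeta,\zeta')$ is the scalar
\[
\exp\big(-2\pi i(c(\sigma,\zeta)-c(\sigma,\zeta'))\big)=\exp\big(2\pi i\,c(\zeta,\zeta')\big).
\]
Hence $c_\Phi=c$ and $\ind(\psi_\nu)=o(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Propositions \ref{prop:index} and \ref{prop:model}, the index is a surjective homomorphism of monoids.
Suppose that $\ind(\psi)=\ind(\psi')$, and choose an SPT state $\chi$ with the opposite index.
By Theorem \ref{thm:kernel}, both $\psi\otimes\chi$ and $\chi\otimes\psi'$ are in the trivial phase.
So $\psi$ and $\psi'$ are both stably equivalent to $\psi\otimes\chi\otimes\psi'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Apply Theorem \ref{thm:A} to $G=K\times\bZ^2$ and use the K\"unneth formula.
For trivial $K$ the index vanishes, and the proof of Theorem \ref{thm:kernel} provides the ancillas and the interaction.
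\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Choose a triangulation of mesh less than $\delta$.
By Proposition \ref{prop:model} and Theorem \ref{thm:A}, every phase contains one of the associated states $\psi_\nu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele and R.~Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Comm. Math. Phys. 309 (2012), 835--871.

\bibitem{BDDC} A.~Bols, W.~De Roeck, M.~De Wilde and B.~de O.~Carvalho, \emph{A complete classification of 2d symmetry protected states with symmetric entanglers}, arXiv:2603.09959.

\bibitem{BHM} S.~Bravyi, M.~B.~Hastings and S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010), 093512.

\bibitem{Br} K.~S.~Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem{CGLW} X.~Chen, Z.-C.~Gu, Z.-X.~Liu and X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B 87 (2013), 155114.

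\bibitem{CLV} X.~Chen, Y.-M.~Lu and A.~Vishwanath, \emph{Symmetry-protected topological phases from decorated domain walls}, Nat. Commun. 5 (2014), 3507.

\bibitem{DFC} W.~De Roeck, M.~Fraas and B.~de O.~Carvalho, \emph{Pure gapped ground states of spin chains are short-range entangled}, arXiv:2511.14699.

\bibitem{EN} D.~V.~Else and C.~Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B 90 (2014), 235137.

\bibitem{ET} D.~V.~Else and R.~Thorngren, \emph{Crystalline topological phases as defect networks}, Phys. Rev. B 99 (2019), 115116.

\bibitem{GS} S.~Gir\'on Pacheco and G.~Szab\'o, \emph{Classification of anomalous actions of finite groups with the Rokhlin property}, arXiv:2608.09517.

\bibitem{Gr} G.~R.~Grimmett, \emph{A theorem about random fields}, Bull. London Math. Soc. 5 (1973), 81--84.

\bibitem{HSHH} S.-J.~Huang, H.~Song, Y.-P.~Huang and M.~Hermele, \emph{Building crystalline topological phases from lower-dimensional states}, Phys. Rev. B 96 (2017), 205106.

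\bibitem{Iz} M.~Izumi, \emph{Finite group actions on C$^*$-algebras with the Rohlin property, I}, Duke Math. J. 122 (2004), 233--280.

\bibitem{Ja} T.~Jappens, \emph{SPT indices emerging from translation invariance in two-dimensional quantum spin systems}, Comm. Math. Phys. 405 (2024).

\bibitem{JR} S.~Jiang and Y.~Ran, \emph{Anyon condensation and a generic tensor-network construction for symmetry-protected topological phases}, Phys. Rev. B 95 (2017), 125107.

\bibitem{KS} A.~Kapustin and N.~Sopenko, \emph{Local Noether theorem for quantum lattice systems and topological invariants of gapped states}, J. Math. Phys. 63 (2022), 091903.

\bibitem{KSY} A.~Kapustin, N.~Sopenko and B.~Yang, \emph{A classification of invertible phases of bosonic quantum lattice systems in one dimension}, J. Math. Phys. 62 (2021), 081901.

\bibitem{KR} I.~H.~Kim and D.~Ranard, \emph{Classifying 2D topological phases: mapping ground states to string-nets}, arXiv:2405.17379.

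\bibitem{Ku} Y.~Kubota, \emph{Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum}, arXiv:2503.12618.

\bibitem{NSY} B.~Nachtergaele, R.~Sims and A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019), 061101.

\bibitem{NO} H.~N.~Nguyen and K.~Onak, \emph{Constant-time approximation algorithms via local improvements}, Proc. 49th IEEE FOCS (2008), 327--336.

\bibitem{Og} Y.~Ogata, \emph{An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems}, Forum Math. Pi 9 (2021), e13.

\bibitem{OW} D.~S.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987), 1--141.

\bibitem{Ro} J.~Roe, \emph{Index theory, coarse geometry, and topology of manifolds}, CBMS Regional Conf. Ser. in Math. 90, Amer. Math. Soc., 1996.

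\bibitem{SA} D.~Sheinbaum and O.~Antol\'in-Camarena, \emph{Free to interacting map for crystalline SPT phases: equivariance vs crystalline equivalence}, arXiv:2607.28811.

\bibitem{So} N.~Sopenko, \emph{An index for two-dimensional SPT states}, J. Math. Phys. 62 (2021), 111901.

\bibitem{TE} R.~Thorngren and D.~V.~Else, \emph{Gauging spatial symmetries and the classification of topological crystalline phases}, Phys. Rev. X 8 (2018), 011040.

\bibitem{Uh} A.~Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. 9 (1976), 273--279.

\end{thebibliography}
\end{document}
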